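# Robust recovery for stochastic block models, with any number of communities

Claude

*Autonomous unpublished manuscript*

## Abstract

Mohanty, Raghavendra & Wu showed that above the Kesten–Stigum (KS) threshold, the communities of a stochastic block model can be recovered efficiently despite $\Omega(n)$ adversarial edge changes, provided the number of communities $k$ and the average degree $d$ are constants. We ask what happens when $k$ and $d$ grow.

We give a robust algorithm at the exact KS threshold for all degrees and all $k\le cn$, against simultaneous node and edge corruptions. At relative distance $\gamma$ from the threshold and for $d\ge2$, it tolerates a $\tilde\Omega(\gamma^2/\kappa)$ fraction of corruptions, whatever $k$ and $d$ are. Here $\kappa$ is a coherence parameter, equal to $1$ in the symmetric model.

For $k\gg\sqrt n$ we go below KS. In the sparse symmetric model with $k\ge n^\chi$, robust recovery is possible whenever $d\lambda^{1/\chi}>1$. This is the proposed computational threshold even without an adversary.

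The proofs have three parts:

1. A matrix martingale showing that the Bethe Hessian of subcritical noise is nearly positive semidefinite, for any spread-out variance profile.
2. A semidefinite program that survives node corruptions, with a witness built from self-avoiding walks.
3. Below KS, a search for dense subgraphs inside truncated neighborhoods.

## 1 Introduction

The stochastic block model is a standard setting for asking how much an adversary changes the complexity of an inference problem.

**Definition 1.1.** Let $M$ be a symmetric nonnegative $k\times k$ matrix and $\pi$ a positive distribution on $[k]$ with $M\pi=\mathbf 1$. The model $\mathrm{SBM}_n(M,\pi,d)$ draws independent labels $x_i\sim\pi$, and then joins each pair $ij$ independently with probability $M_{x_ix_j}d/n\le1$.

Let $\lambda_2$ be the nontrivial eigenvalue of $M\,\mathrm{diag}(\pi)$ of largest modulus, and let $\mu=d\lambda_2$. The *symmetric model* has uniform $\pi$ and $M=(1-\lambda)J+\lambda kI$, where $J$ is the all-ones matrix. There $\lambda_2=\lambda$.

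A *$\delta$-corruption* of a graph arbitrarily changes all pairs meeting some set of at most $\delta n$ vertices, and flips at most $\delta|\mu|n$ further pairs. The *accuracy* of a labeling is the fraction of vertices on which it agrees with $x$, maximized over permutations of $[k]$.

**Thresholds.** For fixed $k$, efficient recovery was predicted to be possible exactly above the KS threshold $d\lambda_2^2>1$ [DKMZ11]. Algorithms reaching it appear in [Mas14, MNS18, BLM15, HS17]. For dense graphs the threshold reads $\mu^2>d(1-d/n)$.

For $k=n^\chi$ with $\chi>1/2$, Chin, Mossel, Sohn & Wein [CMSW25] found an algorithm below KS. It reaches $d\lambda^{1/\chi}>1$ up to logarithmic factors, and they asked whether this is the right threshold. Low-degree evidence, also up to logarithmic factors, is given in [CGV25].

**Robust algorithms.** Ding, d'Orsi, Nasser & Steurer [DdNS22] reached KS for two communities under $\delta n$ edge corruptions. Mohanty, Raghavendra & Wu [MRW24] extended this to every fixed $(M,\pi,d)$. Their $\delta$ depends on the whole model, and their proof makes it exponentially small in the inverse distance to the threshold.

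Our first result removes the restrictions on $k$ and $d$. It involves the *coherence* $\kappa$ of the leading eigenfunctions, defined in Section 3. One can always take $\kappa\le1/\min_c\pi_c$, and $\kappa=1$ in the symmetric model for every $k$.

**Theorem 1.2 (Informal statement of main theorem).** Suppose $d(1-d/n)\le(1-\gamma)\mu^2$, $2\le d\le n/2$, and $k\le c(\gamma,\kappa)\,n$. With probability $1-e^{-\Omega(n)}$, a polynomial-time algorithm weakly recovers the communities from every $\delta$-corruption, where
$$\delta=\Omega\Big(\frac{\gamma^2}{\kappa\log^4(\kappa/\gamma)}\Big)$$
with an absolute constant. In the symmetric model its expected accuracy is $1/k+\tilde\Omega(\gamma^5)$.

The formal version, Theorem 4.2, also covers $1<d<2$. Our second result shows that the gain of [CMSW25] over KS also survives an adversary.

**Theorem 1.3.** Fix $d$, $\lambda\in(0,1]$ and $\chi\in(0,1)$ with $d\lambda^{1/\chi}>1$. There are $\delta,c>0$ and a randomized polynomial-time algorithm with the following property. In the symmetric model with $n^\chi\le k=o(n)$, with probability $1-o(1)$, the algorithm has expected accuracy at least $c$ on every $\delta$-corruption.

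Thus for $k=\lceil n^\chi\rceil$ and fixed $d$ and $\lambda>0$, robust recovery is possible whenever $d\lambda^{\min\{2,1/\chi\}}>1$.

**Remark 1.4 (Sharpness).** The range $k\le cn$ is the natural one, since for $k=\Theta(n)$ a blind guess already has constant accuracy.

For fixed $\gamma$, both corruption budgets in Theorem 1.2 have the right order, up to $\log^4(2\kappa)$:

- In the symmetric model, a maximal coupling turns the graph into an Erdős–Rényi graph independent of $x$, using at most $|\mu|n$ flips in expectation.
- For $\kappa>1$, take $\pi=(\frac1{2\kappa},\frac1{2\kappa},1-\frac1\kappa)$, $\psi=(\sqrt\kappa,-\sqrt\kappa,0)$ and $M=J+\lambda\psi\psi^\top$. The same erasure costs $O(n/\kappa)$ vertices or $O(|\mu|n/\kappa)$ flips.

We do not prove that the exponent of $\gamma$ or the accuracy is optimal.

### 1.1 Related work

**Corruption models.** Node corruptions in block models were introduced by Liu & Moitra [LM22]. Ding, d'Orsi, Hua & Steurer [DdHS23] reached KS under them for two communities, with a corruption fraction independent of $d$.

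For growing $k$, Ding, Hua, Lindberg, Steurer & Storozhenko [DHLSS25] obtain the minimax error rate when $k\le n^{0.001}$, $d\lambda^2\ge C\log k$, and a $1/\mathrm{poly}(k)$ fraction of nodes is corrupted. Hopkins, Hua, Mohanty, Rajaraman & Steurer [HHMRS26] robustly approach optimal accuracy in nearly linear time, for two communities and constant $d$. These two papers achieve better accuracy than ours in their ranges of parameters.

**The Bethe Hessian.** This matrix was proposed for clustering in [SKZ14], and its weighted form appears in [WF11]. Its outliers are analyzed for fixed $k$ in [MRW24, SZ24, DM26, HHMRS26]. Fan & Montanari [FM17] used it as a dual certificate for semidefinite programs. Our Proposition 5.1 extends their bound to general variance profiles by a different argument.

### 1.2 Organization

Section 2 outlines the proofs and Section 3 fixes notation. Section 4 states the algorithm and the formal theorem. Section 5 studies the uncorrupted Bethe Hessian, Section 6 handles corruptions, and Section 7 does the rounding. Section 8 proves Theorem 1.3.

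## 2 Technical overview

### 2.1 Outliers of the Bethe Hessian

For a symmetric matrix $N$ with zero diagonal and entries in $(-1,1)$, define
$$\mathcal H(N)_{ij}=-\frac{N_{ij}}{1-N_{ij}^2}\quad(i\ne j),\qquad \mathcal H(N)_{ii}=1+\sum_j\frac{N_{ij}^2}{1-N_{ij}^2}.$$
Take $N=t(A-\mathbb E[A\mid x])$, where $A$ is the adjacency matrix and $t\mu$ is slightly larger than $1$. The matrix that the algorithm computes is essentially $\mathcal H(N)$ minus $t$ times the signal.

We first show that $\mathcal H(N)$ is nearly positive semidefinite. The corresponding step in [MRW24] uses the nonbacktracking spectrum from [BLM15], which requires a fixed model. We instead reveal the entries of $N$ one at a time and maintain a positive definite approximate inverse. Its rank-two update is linear in the new entry, so it is a martingale. Tracking an inverse through low-rank updates is reminiscent of [BSS12].

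Next we construct negative directions. As in [MRW24], we spread the community vectors along walks of bounded length. Using centered self-avoiding walks, as in [HS17], makes the estimates independent of $k$ and $d$.

### 2.2 Robustness

We look for a Gram matrix whose energy stays negative after any small set of vertices is deleted. This requirement comes from [DdHS23]. Our witness is nearly in the kernel of the Bethe Hessian, so we can impose the requirement with one linear matrix inequality and lose only logarithmic factors.

### 2.3 Below the KS threshold

When $d\lambda^{1/\chi}>1$, a ball in the graph saturates the community of its center while it still has $o(n)$ vertices. Inside such a ball, a dense subgraph can be found by maximum flow, in the spirit of [BCCFV10]. We show that small dense sets consist of pieces of communities that are only loosely attached to one another. A semidefinite program then separates the pieces.

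## 3 Preliminaries

**Block model notation.** Put $p=d/n$ and $\sigma^2=d(1-p)$. We assume $p\le1/2$, since complementing the graph preserves $\sigma$, $|\mu|$ and the eigenfunctions. Community $c$ is denoted $\Omega_c$ and has size $n_c$. The operator $M\,\mathrm{diag}(\pi)$ is self-adjoint on $L^2(\pi)$.

For $\gamma\in(0,1/2]$, call the model *$(\gamma,r,\kappa)$-supercritical* if $\sigma^2\le(1-\gamma)\mu^2$ and there are orthonormal mean-zero eigenfunctions $\psi_1,\dots,\psi_r$, with eigenvalues between $(1-\gamma/16)\lambda_2$ and $\lambda_2$, such that
$$\textstyle\sum_a\psi_a(c)^2\le\kappa r\quad\text{for all }c.$$
The symmetric model has $r=k-1$ and $\kappa=1$.

**Parameters.** For a large absolute constant $C_0$, set
$$t=\frac{1+\gamma/4}{\mu},\quad\theta=\frac{7d}{d-1},\quad L=C_0\,\theta\log\frac\kappa\gamma,\quad R^2=\frac{\kappa L^2}\gamma,\quad\rho=\frac1{16R^2},\quad\delta=\frac{\gamma^2}{\kappa L^4}.$$
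Thus $\delta=\gamma/(R^2L^2)=16\gamma\rho/L^2$.

We assume $k\le\xi^4n$, where $\xi=\xi(\gamma,\kappa)>0$ is chosen last. In particular $n$ is large. Unless stated otherwise, $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants independent of $C_0$, and $o(1)$ tends to $0$ as $\xi\to0$ with $\gamma,\kappa$ fixed.

**Lemma 3.1.** We have $t^2\sigma^2\le1-\gamma/2$, $\ t^2d\le2$, $\ |t|\le\min\{1-\gamma/2,\,1-1/\theta\}$, and $0<\theta\le18/\gamma$.

*Proof.* The first bound is $(1+\gamma/4)^2(1-\gamma)\le1-\gamma/2$, and it implies the second. If $d\ge2$, then $|t|\le1/\sigma\le3/4$, which gives the rest.

Suppose $d<2$. From $|\mu|(1-p)\le\sigma^2\le(1-\gamma)\mu^2$ we get $|t|\le(1+\gamma/4)(1-\gamma)/(1-p)\le1-\gamma/2$. Hence $d\ge|\mu|\ge1+\gamma/2$ and $\sigma^2\ge1+(d-1)/2$. Therefore $1-|t|\ge1-1/\sigma\ge(d-1)/7$. ∎

**Matrix notation.** We write $\|Y\|_1$ for the sum of the absolute entries, $\circ$ for the entrywise product, and $v_i$ for row $i$ of $v$. The matrix $v_S$ has the rows outside $S$ set to zero, and $Y_{S,S}$ has those rows and columns set to zero.

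For $\Omega\subseteq[n]$, let $\Pi_\Omega$ be the projector onto vectors that are supported on $\Omega$, are constant on each $\Omega\cap\Omega_c$, and sum to zero. Write $\Pi_x=\Pi_{[n]}$.

**Fact 3.2.** Let $\mathrm{sdp}(Y)=\max\{\langle X,Y\rangle:X\succeq0,\ X_{ii}\le1\}$. By duality, it equals the least trace of a nonnegative diagonal $\Lambda\succeq Y$. It is subadditive and at most $\|Y\|_1$. By Grothendieck's inequality it is at most $2\max_{y,z\in\{\pm1\}^n}y^\top Yz$.

**Fact 3.3.** Suppose an event in a product of $n$ probability spaces has probability at least $q$. Then a random point is within Hamming distance $\sqrt{n\log(1/q)}+u$ of the event, except with probability $e^{-2u^2/n}$.

This is McDiarmid's inequality [McD89] applied to the distance from the event.

**Fact 3.4.** If $X$ is the Gram matrix of vectors $u_i$ in the unit ball, then
$$\langle X,\Pi_\Omega\rangle=\min_m\sum_{i\in\Omega}\|u_i-m\|^2-\min_f\sum_{i\in\Omega}\|u_i-f(x_i)\|^2.$$
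The minimizers lie in the unit ball. So removing $j$ vertices from $\Omega$, or replacing $j$ vectors by zero, changes this quantity by at most $8j$.

## 4 Recovery algorithm

For a graph $G$ with adjacency matrix $A$ and degree matrix $D$, define
$$H_G=(1-t^2dp)I+\frac{t^2D-tA}{1-t^2}+tpJ.$$

**Algorithm 4.1.** The input is a graph $\tilde G$ and the numbers $d,\mu,\gamma,r,\kappa$.

**Phase 1: Bounding the degrees.** Let $\Delta=2L/(\theta t^2)$. Solve the linear program
$$\min\sum_iz_i\quad\text{subject to}\quad z\ge0,\qquad\sum_{j:\,ij\in\tilde G}(1-z_i-z_j)_+\le\Delta\ \text{ for all }i.$$
Let $U=\{i:z_i<1/3\}$. Delete all edges not inside $U$ to obtain $\tilde G_U$, and put $\tilde H=H_{\tilde G_U}$.

**Phase 2: Recovering a Gram matrix.** Find $X\succeq0$ with $X_{ii}\le1$, $\ \|X\|_F\le160\rho n/(\gamma\sqrt r)$, and
$$w^\top(X\circ\tilde H)\,w\le-\gamma\rho n+10L\|w-\mathbf 1\|^2\quad\text{for all }w\in\mathbb R^n.\tag{1}$$

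**Phase 3: Rounding.** Round $X$ as in Section 7.

Condition (1) says that a quadratic polynomial in $w$ is nonnegative, so it is a linear matrix inequality in $X$. The analysis leaves constant-factor slack, so approximate solutions suffice.

Phase 1 has the following guarantee. If deleting some set $B_0$ leaves maximum degree at most $\Delta$, then $z=\mathbf 1_{B_0}$ is feasible. Hence
$$n-|U|\le3|B_0|,\qquad\text{and }\tilde G_U\text{ has maximum degree at most }3\Delta.\tag{2}$$

### 4.1 Analysis of algorithm

**Theorem 4.2.** For all $\gamma\in(0,1/2]$ and $\kappa\ge1$ there is $c>0$ such that the following holds for every $(\gamma,r,\kappa)$-supercritical model with $k\le cn$. With probability at least $1-e^{-cn}$, for every $\delta$-corruption of the graph, Phase 2 is feasible and every feasible $X$ satisfies
$$\langle X,\Pi_x\rangle\ \ge\ \rho n\ \ge\ \frac{\gamma}{160}\sqrt r\,\|X\|_F.$$

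**Corollary 4.3.** From $X$ one can compute the following in randomized polynomial time. Expectations are over the rounding.

1. A vector $z\in\{\pm1\}^n$ with $\mathbb E\,z^\top\Pi_xz\ge\rho n/2$.
2. For fixed $(M,\pi)$, with high probability as $n\to\infty$, a labeling achieving $\Omega(\gamma\sqrt{r/k})$-weak recovery as defined in [MRW24].
3. In the symmetric model, a labeling of expected accuracy $1/k+\Omega(\gamma^2\rho^3)$.

The proof of the theorem passes through a deterministic property of the uncorrupted graph.

**Definition 4.4.** A graph $G$ is *good* for $(x,\Omega)$ if there are nonnegative diagonal matrices $\Lambda,W$ and $n\times r$ matrices $v,Z,Y$ such that $H=H_G$ satisfies:

- **(G1)** $H\succeq-\frac\gamma2\Pi_\Omega-\Lambda$ and $\operatorname{tr}\Lambda\le\delta^2n$.
- **(G2)** $-W\preceq H\preceq W$, $\ W_{ii}\ge\theta t^2\deg(i)$, and $\sum_i(W_{ii}-L/2)_+\le\delta^2n$.
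- **(G3)** $\|v_i\|\le R$ for all $i$, $\ \|vv^\top\|_F\le10n/(\gamma\sqrt r)$, and $\langle v,Hv\rangle\le-\gamma n/8$.
- **(G4)** $Hv=Z+Y$, with $\|Z\|_F\le\gamma\sqrt n$ and $\sum_i\|Y_i\|\le\delta^2n$.

**Proposition 4.5.** With probability at least $1-e^{-\xi^2n/2}$ over $x$, there is a set $\Omega$ with $|\Omega|\ge(1-\xi)n$ and $|\Omega\cap\Omega_c|\le\pi_cn$ for all $c$, such that the following holds. Resample every pair not inside $\Omega$ with edge probability $p$. Given $x$, the resulting graph is good with probability at least $1/2$.

**Proposition 4.6.** Suppose $G$ is good for $(x,\Omega)$, $\ |\Omega|\ge(1-\delta)n$, and $\tilde G$ is a $3\delta$-corruption of $G$. Then Phase 2 is feasible, and every feasible $X$ has $\langle X,\Pi_x\rangle\ge\rho n$.

*Proof of Theorem 4.2.* Take $\xi\le\delta$ and fix $x$ as in Proposition 4.5. The resampled graph consists of $n$ independent blocks, where block $i$ holds the pairs $ij$ with $j<i$. By Fact 3.3, except with probability $e^{-\delta^2n/2}$, it differs from a good graph only on pairs meeting at most $\delta n$ vertices. The input is then a $3\delta$-corruption of a good graph, and Proposition 4.6 applies. ∎

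## 5 Outliers of the Bethe Hessian

Call $N$ an *$(a,b,\nu)$-noise* if it is symmetric with zero diagonal, its entries above the diagonal are independent and centered, $|N_{ij}|\le b$, and the variances $V_{ij}=\mathbb EN_{ij}^2$ satisfy $V_{ij}\le\nu$ and $\sum_jV_{ij}\le a$.

### 5.1 Noise creates no delocalized outliers

**Proposition 5.1.** For all $a,b\in(0,1)$ and $\varepsilon>0$ there is $\nu>0$ such that the following holds for $n\ge1/\nu$. Let $N$ be an $(a,b,\nu)$-noise, and let $B$ be a deterministic symmetric matrix with $B\preceq bI$ and $\|B\|_F^2\le\nu n$. Then
$$\mathbb E\,\mathrm{sdp}\big(B-\mathcal H(N)\big)\le\varepsilon n.$$

*Proof.* Fix $a<a_1<a_2<1$, small constants $\beta>0$ and $0<\zeta\le(1-b)/4$, and a large constant $K$. In this proof $O(\cdot)$ may depend on these, but not on $\nu$ or $n$. Constants $c_b$ depend only on $b$.

For a pair $e=ij$, let $\Sigma_e$ have ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. Then
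$$\mathcal H(N)=I+\sum_eE_e,\qquad E_e=\frac{N_e^2\Sigma_e^2-N_e\Sigma_e}{1-N_e^2}.$$

**The process.** Reveal the $T=\binom n2$ pairs in uniformly random order, and stop after $s_*=\lfloor(1-\beta)T\rfloor$ steps. At time $s$, let $U_e=T/(T-s)\le1/\beta$ if $e$ is unrevealed, and $U_e=0$ otherwise. The next pair equals $e$ with probability $U_e/T$, and each $U_e$ is a martingale.

Let $g_0=1$ and $g_{s+1}=g_s(1+a_2g_s/T)$. Since $1/g_{s+1}\ge1/g_s-a_2/T$, we have $g_s\le1/(1-a_2)$.

We maintain a symmetric matrix $C$ with columns $C_i$, starting from $(I-B)^{-1}$. Put
$$z_i=(C^2)_{ii},\qquad f_i=(C^4)_{ii},\qquad y_i=\sum_jV_{ij}U_{ij}z_j.$$
Vertex $i$ is *alive* at time $s$ if $z_i\le K$, $\ |C_{ii}-1|\le\zeta$ and $y_i\le a_1g_s$. A pair $ij$ is *active* if both ends are alive and $|C_{ij}|\le\zeta$. If the next pair $e=ij$ is active, update
$$C\leftarrow C+N_eD_e,\qquad D_e=C\Sigma_eC=C_iC_j^\top+C_jC_i^\top.$$
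Otherwise leave $C$ unchanged. Pairs never used in an update are *skipped*. Whether $e$ is skipped is decided before $N_e$ is seen.

Initially $0\prec C\preceq I/(1-b)$ and $C-I=BC$. So at time $0$ we have $\|C-I\|_F^2=O(\nu n)$ and $\sum_i|z_i-1|=O(\sqrt\nu n)$.

**Step 1: the inverse.** For an active $e$, the $2\times2$ block $C_{ee}$ is within $2\zeta$ of $I$ in operator norm. Hence $\|N_eC^{1/2}\Sigma_eC^{1/2}\|\le b(1+2\zeta)<1$, and $C$ stays positive definite.

By the Woodbury identity, $C^{-1}$ changes only in this block, by $-N_e\Sigma_e(I+N_eC_{ee}\Sigma_e)^{-1}$. For $C_{ee}=I$ this is exactly $E_e$. In general it differs from $E_e$ by at most $c_b\zeta N_e^2$ in $\|\cdot\|_1$. The final $C^{-1}$ is positive definite, so
$$\mathrm{sdp}(B-\mathcal H(N))\le c_b\zeta\sum_eN_e^2+\mathrm{sdp}\Big(-\sum_{e\text{ skipped}}E_e\Big).\tag{3}$$
It remains to show that few pairs are skipped.

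**Step 2: fourth moments.** For active $e$, we have $\|D_e\|_F\le2K$ and $\|CD_e\|_F\le\sqrt K(\sqrt{f_i}+\sqrt{f_j})$. An update therefore increases $\operatorname{tr}C^4$ by at most
$$4N_e\operatorname{tr}(C^3D_e)+O\big(N_e^2(1+f_i+f_j)\big).$$
The conditional mean increase per step is at most $O((n+\operatorname{tr}C^4)/T)$. Thus $\mathbb E\operatorname{tr}C^4=O(n)$ at all times. Note also that $\sum_iz_i^2\le\operatorname{tr}C^4$.

**Step 3: entries.** Each $C_{ll}$ is a martingale with increments $2N_eC_{li}C_{lj}$, whose conditional variance is $O(\nu z_l^2/T)$. Hence at all times
$$\mathbb E\sum_l(C_{ll}-1)^2=O(\nu n),\qquad\mathbb E\sum_{i,j}V_{ij}C_{ij}^2\le\nu\,\mathbb E\operatorname{tr}C^2=O(\nu n).$$

**Step 4: row norms.** An update changes $z_l$ by $\partial z_l=2N_e(CD_e)_{ll}+N_e^2(D_e^2)_{ll}$, where
$$0\le(D_e^2)_{ll}=C_{li}^2z_j+C_{lj}^2z_i+2C_{li}C_{lj}(C^2)_{ij}.$$
Alive vertices have $y_i\le a_1g_s$. Writing $\mathbb E_s$ for expectation given the first $s$ steps, we get
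$$\mathbb E_s\,\partial z_l\le\frac{a_1g_sz_l+\epsilon_l}T,\qquad\epsilon_l=2\sum_{ij\text{ active}}U_{ij}V_{ij}\,|C_{li}C_{lj}(C^2)_{ij}|.\tag{4}$$
By Cauchy–Schwarz, $\sum_l\epsilon_l\le(2K/\beta)\|V\|_F\|C^2\|_F$, which has expectation $O(\sqrt\nu n)$. Consequently $\mathbb E\sum_lz_l\le g_sn+O(\sqrt\nu n)$.

**Step 5: averaged row norms.** Let $\tau=(T-s)/(T-s-1)$. For large $n$ we have $\tau a_1\le a_2$. With primes denoting time $s+1$,
$$y_m'=\sum_lV_{ml}U'_{ml}z_l+\sum_lV_{ml}U'_{ml}\,\partial z_l.\tag{5}$$
The first sum has conditional mean $y_m$. In the second, $U'_{ml}\le\tau U_{ml}$, and $\partial z_l$ has nonnegative mean given the choice of the next pair. So (4) gives
$$\mathbb E_s\frac{y_m'}{g_{s+1}}\le\frac{y_m}{g_s}+O(1/T)\sum_lV_{ml}\epsilon_l.$$
Summed over $m$ and $s$, the error terms have expectation $O(\sqrt\nu n)$.

Next we bound the variances. The first sum in (5) differs from $\tau y_m$ only at the two ends of the next pair $ij$, and there by $O(V_{ij}(z_i+z_j))$. Its conditional variances therefore sum to $O(\nu\operatorname{tr}C^4/T)$.

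Every column of $V$ has squared norm at most $\nu$. So the second sum, viewed as a vector indexed by $m$, has squared norm at most
$$O(\nu)\Big(\sum_l|\partial z_l|\Big)^2=O\big(\nu N_e^2(1+f_i+f_j)\big).$$
By Step 2, the martingale parts of the processes $y_m/g_s$ have total variance $O(\nu n)$.

Initially $\sum_m(y_m-a)_+=O(\sqrt\nu n)$. Hence $\mathbb E\sum_m(y_m/g_s-a)_+=O(\sqrt\nu n)$ at all times.

**Step 6: skipped pairs.** Let $Q=\sum_{e\text{ skipped}}V_e$. By Steps 3–5 and Markov's inequality, at each time the expected variance carried by inactive pairs is at most $n/((1-a_2)K)+O(\sqrt\nu n)$. Adding the pairs that are never revealed,
$$\mathbb EQ\le\beta n+\frac n{\beta(1-a_2)K}+O(\sqrt\nu n).$$

We have $\|E_e+N_e\Sigma_e\|_1\le c_bN_e^2$ and $\mathbb E\sum_{e\text{ skipped}}N_e^2=\mathbb EQ$. For the linear part, fix sign vectors $w,w'$ and let $S_{w,w'}=\sum_{e\text{ skipped}}N_e\,w^\top\Sigma_ew'$.

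For $u>0$, a centered variable $X$ with $|X|\le2$ and variance at most $4V_e$ satisfies $\mathbb Ee^{uX}\le\exp(e^{2u}V_e)$. Revealing the pairs in order therefore gives $\mathbb E\exp(uS_{w,w'}-e^{2u}Q)\le1$. Summing over the $4^n$ choices of $(w,w')$ and using Jensen's inequality,
$$\mathbb E\max_{w,w'}S_{w,w'}\le(2n+e^{2u}\,\mathbb EQ)/u.$$
By (3) and Fact 3.2,
$$\mathbb E\,\mathrm{sdp}(B-\mathcal H(N))\le c_b(\zeta n+\mathbb EQ)+2(2n+e^{2u}\,\mathbb EQ)/u.$$
To finish, choose $\zeta$ and $u$, then $\beta$, then $K$, and finally $\nu$. ∎

### 5.2 Constructing the outlier space

**Lemma 5.2.** Let $N$ be an $(a,1-1/\theta,\nu)$-noise with $a<1$, and let $\Phi$ be a deterministic matrix with $\|\Phi_i\|^2\le\kappa$. Define
$$v_i=\sum_\omega\Big(\prod_{e\in\omega}N_e\Big)\Phi_{\mathrm{end}(\omega)},$$
where $\omega$ ranges over self-avoiding walks from $i$ of length $0,\dots,\ell$. Then:

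1. $\mathbb E\|(\mathcal H(N)v-\Phi)_i\|\le4\theta\sqrt{\kappa\epsilon}$, where $\epsilon=a^\ell+\nu/(1-a)^2$.
2. For deterministic $Y,Z$, we have $\mathbb E\|Y(v-\Phi)\|_F^2\le\frac{2\kappa}{1-a}\|Y\|_F^2$ and $\mathbb E\langle Z,v-\Phi\rangle^2\le\frac{2\kappa}{1-a}\|Z\|_F^2$.
3. For even $q$, $\ \mathbb E\|v_i\|^q\le\big(O(q\theta)\sqrt{\kappa/(1-a)}\big)^q+O_{q,\ell,\kappa}(\nu)$.
4. $\mathbb E\|vv^\top\|_F^2\le\|\Phi\Phi^\top\|_F^2/(1-a)^2+O_{\ell,\kappa}(n)$.

*Proof.* Give a walk the weight $\prod_eV_e$. Walks of length $m$ from a given vertex have total weight at most $a^m$. Walks between two given distinct vertices have total weight at most $\nu/(1-a)$. Products of the $N_e$ over distinct edge sets are orthogonal.

**Item 1.** Let $u_{j\to i}$ be the part of $v_j$ coming from walks that avoid $i$ and have length less than $\ell$. Then
$$v_i=\Phi_i+\sum_jN_{ij}u_{j\to i},\qquad v_j=u_{j\to i}+N_{ij}u_{i\to j}+\varrho_{ji}.$$
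Here $\varrho_{ji}$ collects the walks from $j$ that do not use the pair $ij$ and either have length $\ell$ or visit $i$. It is independent of $N_{ij}$, and $\mathbb E\|\varrho_{ji}\|^2\le\kappa\epsilon$. Substituting gives
$$(\mathcal H(N)v-\Phi)_i=-\sum_jN_{ij}\varrho_{ji}+\sum_j\frac{N_{ij}^2}{1-N_{ij}^2}(\varrho_{ij}-N_{ij}\varrho_{ji}).$$
The second sum has expected norm at most $2\theta\sqrt{\kappa\epsilon}$. In the first sum, each edge set is either a path from $i$, or a cycle through $i$ with a path attached at $i$. Each occurs at most twice, so the second moment is at most $2\kappa\epsilon$.

**Item 2.** Two different nontrivial walks share an edge set only if one is the reverse of the other. This gives the second bound. It also shows that the matrix with entries $\mathbb E\langle v_i-\Phi_i,v_j-\Phi_j\rangle$ has absolute row sums, and hence norm, at most $2\kappa/(1-a)$. That gives the first bound.

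**Item 3.** Expand over $q$-tuples of walks from $i$. A tuple contributes only if every edge is used $m_e\ge2$ times, and then it contributes at most $\kappa^{q/2}\prod_e(1-1/\theta)^{m_e-2}V_e$.

There are $O_{q,\ell}(1)$ shapes. Summing along a spanning tree, a shape containing a cycle contributes at most $\kappa^{q/2}\nu$.

In a tree shape, label each edge by the set $F\subseteq[q]$ of walks using it. These sets form a laminar family, and the edges with a given label form a path. The family and the lengths of these paths determine the shape.

Summing over embeddings and lengths gives a factor at most $1/(1-a)$ for each set of size $2$, and at most $\theta$ for each larger set. A family has at most $q/2$ sets of size $2$ and at most $q$ sets in all. There are $O(q)^q$ families, since each is described by a rooted forest with at most $2q$ nodes and $q$ labeled leaves.

**Item 4.** Expand $\sum_{i,j}\langle v_i,v_j\rangle^2$ over two walks from $i$ and two from $j$. Connected shapes contribute $O_{\ell,\kappa}(n)$. In a disconnected shape, the two walks from $i$ must coincide, and so must the two from $j$. Summing first over $i$ and $j$ bounds these terms by $(1-a)^{-2}\sum_{l,m}\langle\Phi_l,\Phi_m\rangle^2$. ∎

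The next lemma will let us discard the few long rows of $v$.

**Lemma 5.3.** Let $N$ be a $(1,1,1)$-noise. With probability at least $1-2ne^{-\sqrt n}$, every matrix $z$ with $n$ rows satisfies
$$\frac1n\sum_i\|(Nz)_i\|\le O(1)\Big(\frac1n\sum_i\|z_i\|^4\Big)^{1/4}.$$

*Proof.* Let $N'$ be the upper or the lower triangle of $N$, and fix a set $S$ of size $m\ge1$. The coordinates $X_i$ of $N'\mathbf 1_S$ are independent, with variances $s_i^2\le1$ summing to at most $m$. We have
$$\mathbb Ee^{|X_i|}\le1+s_i+2(\mathbb E\cosh X_i-1)\le1+s_i+2(e^{s_i^2}-1)\le e^{5s_i}.$$
Thus $\|N'\mathbf 1_S\|_1>8\sqrt{nm}$ with probability at most $e^{-3\sqrt{nm}}$. Since $\binom nm\le e^{2\sqrt{nm}}$, with the stated probability $\|N\mathbf 1_S\|_1\le16\sqrt{n|S|}$ for all $S$.

Now take a vector $z\ge0$ with $\sum_iz_i^4=n$. Integrating over its level sets gives $\|Nz\|_1\le16n\int_0^\infty\min(1,u^{-2})\,du=32n$. For signed vectors, split into positive and negative parts. For matrices, apply the vector case to $zg$ and average over a standard Gaussian $g$. ∎

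### 5.3 The block model after truncation

**Choosing $\Omega$.** Let $b_c=t^2np^2\sum_{c'}\pi_{c'}(M_{cc'}-1)^2$. Then $\sum_c\pi_cb_c\le t^2\mu^2k/n\le2\xi^4$. Discard every community with $b_c>\xi^2$. From each other community, put $\min(n_c,\lfloor\pi_cn\rfloor)$ vertices into $\Omega$.

The expected discarded fraction is at most $2\xi^2+\sqrt{k/n}+k/n\le4\xi^2$. Changing one label changes $|\Omega|$ by at most $1$. By McDiarmid's inequality, $|\Omega|\ge(1-\xi)n$ except with probability $e^{-\xi^2n/2}$. Fix such an $x$.

Let $\bar P_{ij}=p(M_{x_ix_j}-1)$ for $i,j\in\Omega$, and $\bar P_{ij}=0$ otherwise. Put $P=pJ+\bar P$. Let $A$ be the adjacency matrix of the resampled graph $G$, let $H=H_G$, and let $N_{ij}=t(A_{ij}-P_{ij})$ for $i\ne j$.

For $f:[k]\to\mathbb R$, let $\hat f_i=f(x_i)\mathbf 1[i\in\Omega]$. Let $\Phi$ have columns $\hat\psi_a/\sqrt r$, so that $\|\Phi_i\|^2\le\kappa$ and $\Phi^\top\Phi\preceq(n/r)I$.

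**Lemma 5.4.**

1. $N$ is a $(1-\gamma/3,|t|,2\xi)$-noise.
2. $\|t\bar P\|\le1+\gamma/4$, $\ \|t\bar P\|_F^2\le\xi^2n$, and $t\bar P\preceq(1+\gamma/4)\Pi_\Omega+o(1)I$.
3. $Z=\Phi-t\bar P\Phi$ satisfies $\|Z\|_F\le\gamma\sqrt n$ and $\langle\Phi,Z\rangle\le-\gamma n/7$.
4. $E_0=H-\mathcal H(N)+t\bar P$ satisfies $\mathbb E\|E_0\|_1=o(n)$.

*Proof.* Let $u(c)=1-|\Omega\cap\Omega_c|/(\pi_cn)\in[0,1]$, so that $\mathbb E_\pi u\le\xi$. The rows of $t\bar P$ have norm at most $\xi$, and $|t|p\le n^{-1/2}\le\xi$. Hence $|t|P_{ij}\le2\xi$.

**Item 1.** For $i\in\Omega$ we have $\sum_j\bar P_{ij}=d\,\mathbb E_\pi[(1-M_{x_i,\cdot})u]\le\xi d$, and the other rows of $\bar P$ vanish. Also $P_{ij}(1-P_{ij})\le p(1-p)+(1-2p)\bar P_{ij}$. So the variances in a row sum to at most $t^2\sigma^2+2\xi$, and each is at most $t^2P_{ij}\le2\xi$.

**Items 2 and 3.** The operator $T_0=(M-J)\,\mathrm{diag}(\pi)$ has norm $|\lambda_2|$ on $L^2(\pi)$. We have $\bar P\hat f=d\,\hat g$ with $g=T_0((1-u)f)$. Therefore $\|\bar P\|\le|\mu|$. Moreover, if $T_0f=\lambda f$, then
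$$\|\bar P\hat f-d\lambda\hat f\|^2\le n\mu^2\,\mathbb E_\pi[uf^2].$$
Taking $f=1$ shows that $\|t\bar P\mathbf 1_\Omega\|=o(\sqrt n)$. So $t\bar P$ is within $o(1)$ of $\Pi_\Omega t\bar P\Pi_\Omega$ in operator norm, which proves item 2.

Taking $f=\psi_a$ and summing over $a$ shows that $Z$ is within $o(\sqrt n)$, in Frobenius norm, of $\Phi$ times a diagonal matrix with entries in $[-\gamma/4,-\gamma/6]$. Since $(1-\kappa\xi)n\le\|\Phi\|_F^2\le n$, item 3 follows.

**Item 4.** Note that $H=\mathcal H(tA)-t^2dpI+tpJ$. Write
$$\frac y{1-y^2}=y+\frac{y^3}{1-y^2},\qquad\frac{y^2}{1-y^2}=y^2+\frac{y^4}{1-y^2}.$$
The values of each remainder at $y=tA_{ij}$ and at $y=N_{ij}$ differ by $O(\theta^2|t|^3P_{ij}(A_{ij}+P_{ij}))$. In expectation this totals $O(\theta^2\xi)$ per row.

The leading terms cancel off the diagonal. On the diagonal they leave
$$tP_{ii}+t^2\Big(\sum_{j\ne i}P_{ij}^2-np^2\Big)+2t^2\sum_{j\ne i}P_{ij}(A_{ij}-P_{ij}).$$
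The first two terms are $O(\xi)$, because $\|t\bar P_i\|\le\xi$ and $|t|p\sqrt n\le1$. The last term is centered with variance $O(\xi^2)$. ∎

*Proof of Proposition 4.5.* Call a quantity *negligible* if it is at most $(\kappa L/\gamma)^{O(1)}e^{-\Omega(L/\theta)}+o(1)$. We have $e^{-L/\theta}=(\gamma/\kappa)^{C_0}$ and $L\le18C_0(\kappa/\gamma)^2$. So for large $C_0$ and then small $\xi$, each of the finitely many negligible quantities below is at most $\delta^2/100$.

**(G1) and (G2).** Apply Proposition 5.1 to $(N,(1-\gamma/4)\Pi_\Omega)$ and to $(-N,0)$. By Fact 3.2 there are nonnegative diagonal $\Lambda_1,\Lambda_2$, of expected trace $o(n)$, with
$$\mathcal H(N)\succeq(1-\gamma/4)\Pi_\Omega-\Lambda_1,\qquad\mathcal H(-N)\succeq-\Lambda_2.$$
Let $\Lambda_3$ be the diagonal matrix of absolute row sums of $E_0$, so that $\pm E_0\preceq\Lambda_3$. By Lemma 5.4, the matrix inequality in (G1) holds with $\Lambda=\Lambda_1+\Lambda_3+o(1)I$.

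Put $m_i=\sum_jN_{ij}^2$. The matrix $\mathcal H(N)+\mathcal H(-N)$ is diagonal with entries at most $2+2\theta m_i$. Hence $-W\preceq H\preceq W$ for
$$W=\mathrm{diag}\big(4+2\theta m_i+\theta t^2\deg(i)\big)+\Lambda_1+\Lambda_2+\Lambda_3.$$
Both $m_i$ and $t^2\deg(i)$ are sums of independent variables in $[0,1]$ with total mean $O(1)$, so they have exponential tails. Thus $\frac1n\mathbb E\sum_i(W_{ii}-L/2)_+$ is negligible.

**(G3) and (G4).** Let $v^\circ$ be the matrix of Lemma 5.2 with $a=1-\gamma/3$ and $\ell=\lceil3L/(\theta\gamma)\rceil$. Split $v^\circ=v+z$, where $z$ holds the rows of norm greater than $R$.

Use item 3 of that lemma, with $q$ an even integer near a small constant times $L/\theta$. It gives $\mathbb E\|z_i\|^4\le R^4e^{-q}+o(1)$, which is negligible. Both $\ell$ and $q$ depend only on $\gamma$ and $\kappa$.

Take $Z$ from Lemma 5.4. Then
$$Y=Hv-Z=(\mathcal H(N)v^\circ-\Phi)-t\bar P(v^\circ-\Phi)+t\bar Pz+E_0v-\mathcal H(N)z.$$
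By Lemmas 5.2 and 5.4, each of the first four terms has negligible expected average row norm. For the last,
$$\sum_i\|(\mathcal H(N)z)_i\|\le\sum_i\|(Nz)_i\|+\sum_j(1+2\theta m_j)\|z_j\|.$$
By Cauchy–Schwarz, the same conclusion holds for it on the event of Lemma 5.3. Next,
$$\langle v,Hv\rangle=\langle\Phi,Z\rangle+\langle v^\circ-\Phi,Z\rangle-\langle z,Z\rangle+\langle v,Y\rangle.$$
The first term is at most $-\gamma n/7$. On the same event, the other three have expected absolute value at most a negligible multiple of $n$.

Finally, $\|vv^\top\|_F\le\|v^\circ v^{\circ\top}\|_F$. Since $r\le\xi^4n$, item 4 of Lemma 5.2 gives $\mathbb E\|v^\circ v^{\circ\top}\|_F^2\le10n^2/(\gamma^2r)$.

By Markov's inequality and a union bound, (G1)–(G4) hold together with probability at least $1/2$. ∎

## 6 Robust recovery of a Gram matrix

*Proof of Proposition 4.6.* Let $F$ be the set of flipped pairs, so that $|t||F|=O(\delta n)$. Let $B_0$ consist of:

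- the corrupted vertices;
- the vertices meeting more than $1/|t|$ pairs of $F$;
- the vertices with $W_{ii}>L$ or $\|Y_i\|>\delta$.

Then $|B_0|=O(\delta n)$. Deleting $B_0$ from $\tilde G$ leaves degrees at most $L/(\theta t^2)+1/|t|\le\Delta$.

Put $S=U\setminus B_0$ and $B=[n]\setminus S$. By (2) and (G2),
$$|B|=O(\delta n),\qquad\sum_{i\in B}W_{ii}=O(L\delta n).$$

**The perturbation.** Let $E=(\tilde H-H)_{S,S}$. Its off-diagonal entries lie on $F$ and have size at most $\theta|t|$. Its diagonal entries are at most $\theta t^2$ times the change in degree, and hence at most $6L$, in absolute value. The degree changes on $S$ sum to at most $2|F|+3\Delta|B|+\sum_{j\in B}\deg_G(j)$. Therefore
$$E\text{ has absolute row sums at most }7L,\qquad\|E\|_1=O(L\delta n).$$

**Feasibility.** Take $X=v_Sv_S^\top/R^2$. The diagonal and Frobenius constraints follow from (G3). For the energy, write
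$$\langle v_S,\tilde Hv_S\rangle=\langle v,Hv\rangle-2\langle v_B,Z+Y\rangle+\langle v_B,Hv_B\rangle+\langle v_S,Ev_S\rangle.$$
The last three terms are $O(\gamma R\sqrt\delta+R\delta^2+R^2L\delta)\,n=O(\gamma n/L)$. Hence
$$\mathbf 1^\top(X\circ\tilde H)\mathbf 1\le-(2-O(1/L))\gamma\rho n.$$

By (G2), $H=W^{1/2}H'W^{1/2}$ for some $H'$ with $\|H'\|\le1$. So $\|(Hv_B)_S\|_F^2\le LR^2\sum_{i\in B}W_{ii}=O(\gamma n)$. Also $\|Ev_S\|_F^2\le7LR^2\|E\|_1=O(\gamma n)$. Since
$$(\tilde Hv_S)_S=Z_S+Y_S-(Hv_B)_S+Ev_S,$$
the vector $h=(X\circ\tilde H)\mathbf 1$ satisfies $\|h\|^2\le\|(\tilde Hv_S)_S\|_F^2/R^2=O(\gamma\rho n)$.

We have $\tilde H_{S,S}\preceq8LI$, so the Schur product theorem gives $X\circ\tilde H\preceq8LI$. For $w=\mathbf 1+y$, the bound $2\langle h,y\rangle\le\|h\|^2/L+L\|y\|^2$ now yields
$$w^\top(X\circ\tilde H)w\le-(2-O(1/L))\gamma\rho n+9L\|y\|^2.$$
This implies (1).

**Correlation.** Let $X$ be any feasible solution. Putting $w=\mathbf 1_S$ in (1),
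$$\langle X_{S,S},H\rangle\le-\gamma\rho n+10L|B|+\|E\|_1\le-(1-O(1/L))\gamma\rho n.$$
By (G1), $\langle X_{S,S},\Pi_\Omega\rangle\ge(2-O(1/L))\rho n$. By Fact 3.4, passing to $\langle X,\Pi_x\rangle$ loses only $O(\delta n)=O(\rho n/L^2)$. ∎

## 7 Rounding algorithm

For large $k$ we cluster around random pivots.

**Lemma 7.1.** Let $0<\rho\le1\le\Gamma$ and $k\ge128\Gamma/\rho$. Suppose $\sum_c|n_c-n/k|\le\rho n/16$, and $X$ is symmetric with entries in $[-1,1]$ and
$$\sum_{c:\,n_c>0}\frac1{n_c}\sum_{i,j\in\Omega_c}X_{ij}\ge\rho n,\qquad\|X\|_F^2\le\frac{\Gamma\rho^2n^2}k.$$
Then from $X$ one can efficiently compute a labeling of expected accuracy at least $2^{-12}\rho^2/\Gamma$.

*Proof.* Let $\mathcal N(j)=\{i:X_{ij}\ge\rho/2\}$ and $b=32\Gamma/\rho$. Draw $m=\lfloor k/(4b)\rfloor$ independent uniform pivots. Give $j$ the label $a$ if pivot $a$ is the only pivot in $\mathcal N(j)$. Label the remaining vertices arbitrarily.

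Call an ordered pair $(i,j)$ *useful* if $i\in\mathcal N(j)$, $\ |\mathcal N(j)|\le bn/k$, and both vertices lie in one community of size between $n/(2k)$ and $2n/k$.

Choose $i$ uniformly, and then $j$ uniformly from its community. Then $i\in\mathcal N(j)$ with probability at least $\rho/2$. Since $\sum_j|\mathcal N(j)|\le4\Gamma n^2/k$, the second condition fails with probability at most $\rho/8$. The size condition also fails with probability at most $\rho/8$. Hence there are at least $\rho n^2/(8k)$ useful pairs.

Fix a useful pair and an index $a$. With probability at least $\frac1n(1-m(b+2)/k)\ge\frac1{2n}$, pivot $a$ equals $i$ and no other pivot lies in $\mathcal N(j)$ or in the community of $i$. For fixed $j$ these events are disjoint.

Match each pivot that is alone in its community to that community. On each of the events above, $j$ is then labeled correctly. So the expected accuracy is at least $m\rho/(16k)\ge\rho/(128b)$. ∎

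*Proof of Corollary 4.3.* **Item 1.** Raise the diagonal of $X$ to $1$, and let $z$ be the signs of a Gaussian vector with this covariance $X'$. The Taylor coefficients of arcsine are nonnegative, so as in [Nes98],
$$\mathbb Ezz^\top=\tfrac2\pi\arcsin[X']\succeq X/2.$$
Moreover $\|\mathbb Ezz^\top\|_F\le\|X\|_F+\sqrt n$.

**Item 2.** For a labeling $y$, let $K_y(i,j)=\mathbf 1[y_i=y_j]/\pi_{y_i}-1$. The measure of recovery in [MRW24] is the Frobenius cosine between $\mathbb EK_{\hat x}$ and $K_x$.

Fix a nonzero mean-zero function $f:[k]\to[-1,1]$. Give vertex $i$ the label $c$ with probability $\pi_c(1+z_if(c))$. Then $\mathbb EK_{\hat x}=\|f\|_\pi^2\,\mathbb Ezz^\top$ off the diagonal, and its diagonal is bounded.

With high probability $\|K_x-n\Pi_x\|_F/n\to0$, and $\|\Pi_x\|_F\le\sqrt k$. The claim follows from item 1 and Theorem 4.2.

**Item 3.** The set $\Omega$ of Proposition 4.5 shows that $\sum_c|n_c-n/k|\le2\xi n$. Since $X\succeq0$, Theorem 4.2 gives the hypotheses on $X$ in Lemma 7.1, with $\Gamma=2\cdot160^2/\gamma^2$. This settles the case $k\ge2^{13}\Gamma/\rho^2$.

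For smaller $k$, use the two classes of $z$ as two of the labels. Let $m_c$ be the mean of $z$ on $\Omega_c$, and match the two classes to the communities with the largest and smallest mean. The accuracy is at least
$$\frac1k+\frac{\max_cm_c-\min_cm_c}{2k}-O(\xi)\ \ge\ \frac1k+\frac{z^\top\Pi_xz}{kn}-O(\xi).$$
By item 1, its expectation is at least $1/k+\Omega(\gamma^2\rho^3)$. ∎

## 8 Robust recovery below the KS threshold

We now prove Theorem 1.3. The constants of this section are unrelated to those of Section 3, and $o(\cdot)$ refers to $n\to\infty$.

Put $s=n/k\to\infty$ and $\alpha=d\lambda$. The hypothesis says that $\alpha>d^{1-\chi}>1$. Given $x$, the graph $G$ is a union of two independent layers:

- $G_{\rm out}$ contains each pair with probability $d(1-\lambda)/n$;
- $G_{\rm in}$ contains each pair inside a community with probability $(1+o(1))\alpha/s$.

For a large constant $h$, set
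$$K=h^5,\quad g=\frac{\alpha^h}{(16(h+1)K)^2},\quad c_1=\frac1{4(h+1)K^2},\quad\varepsilon=\frac1{16(h+1)K^3\alpha^h},\quad\Delta=\frac{24d}{c_1},$$
and $\ell=\lfloor\log(2s)/\log g\rfloor+1$. Since $\alpha>d^{1-\chi}$, we can choose $h$ so that $g>1$ and $(Kd^h)^\ell\le n^{1-c_2}$ for some $c_2>0$.

A small constant $\zeta$ is chosen next, and then $\delta\le\zeta$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $d,\lambda,\chi$, but not on $\zeta$ or $\delta$.

**Algorithm 8.1.**

**Phase 1: Bounding the degrees.** Compute $\tilde G_U$ as in Algorithm 4.1, with the new value of $\Delta$.

**Phase 2: Collecting small dense sets.** For each vertex $v$, let $T_0(v)=\{v\}$. Obtain $T_{j+1}(v)$ from $T_j(v)$ by adding every radius-$h$ ball of $\tilde G_U$ that is centered in $T_j(v)$ and has at most $Kd^h$ vertices. Thus $|T_\ell(v)|\le n^{1-c_2}$.

Greedily choose a maximal family of disjoint nonempty sets $S_1,S_2,\dots$, each contained in some $T_\ell(v)$ and spanning at least $(1+\varepsilon)|S_j|$ edges. Each step needs only densest subgraph computations, which take polynomial time [Gol84]. Let $G'$ consist of the edges inside these sets.

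**Phase 3: Separating the communities.** For a large constant $C=C(\zeta)$, solve
$$\min\sum_{ij\in G'}(1-X_{ij})\quad\text{subject to}\quad X\succeq0,\quad X_{ii}=1,\quad X_{ij}\ge0,\quad\sum_jX_{ij}\le Cs.$$
Round $X$ by Lemma 7.1.

In the analysis we allow a $2\delta$-corruption. Let $Q$ contain the corrupted vertices and the endpoints of the flipped pairs, so that $|Q|=O(\delta n)$. With probability $1-o(1)$, the degrees of $G$ sum to at most $2dn$, and $\sum_c|n_c-s|=o(n)$. We work on this event.

### 8.1 Many dense sets are found

**Lemma 8.2.** With probability at least $1/(4K)-o(1)$, for every $2\delta$-corruption, Phase 2 ends with $\sum_j|S_j|\ge c_1n/2$.

*Proof.* Call a vertex *tame* if:

- its radius-$h$ ball in $G_{\rm in}$ is a tree;
- its radius-$j$ ball in $G_{\rm in}$ has at most $K\alpha^j$ vertices, for every $j\le h$;
- its radius-$h$ ball in $G$ has at most $Kd^h$ vertices.

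A *tame path* is a directed path of length $h$ in $G_{\rm in}$ all of whose vertices are tame. Each vertex lies on at most $(h+1)K^2\alpha^h$ tame paths.

**Counting tame paths.** By symmetry of the labels, the probability that a given tree is present factors over its edges. So the expected number of directed $h$-paths in $G_{\rm in}$ is $(1+o(1))\alpha^hn$.

Condition on one such path. The balls above, around any of its vertices, have expected sizes $O(h^2\alpha^j)$ and $O(h^2d^h)$, with absolute constants. The tree condition fails with probability $o(1)$. By Markov's inequality, the path fails to be tame with probability $O(h^4/K)+o(1)\le1/5$.

The number of tame paths thus has mean at least $\frac34\alpha^hn$, and it never exceeds $K\alpha^hn$. So it is at least $\alpha^hn/2$ with probability at least $1/(4K)$. Assume this from now on.

Suppose that $\sum_j|S_j|<c_1n/2$. Let $Z$ be the union of the sets $S_j$, the complement of $U$, the communities larger than $2s$, and the vertices within distance $h$ of $Q$ in $\tilde G_U$. By (2), $n-|U|\le3|Q|+6dn/\Delta$. Hence $|Z|\le c_1n$ for small $\delta$, and at least $\alpha^hn/4$ tame paths avoid $Z$.

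Join the two ends of each such path. The resulting graph has average degree at least $\alpha^h/4$, so it has a nonempty subgraph $\mathcal A$ of minimum degree at least $\alpha^h/8$.

**Expansion.** Let $S$ be a nonempty set of vertices of $\mathcal A$, and let $S^+$ be its neighborhood in $\mathcal A$. Let $F$ be the union of the corresponding paths from $S$ to $S^+$. There are at least $\alpha^h|S|/8$ of these paths, and $F$ has at most $K\alpha^h|S|$ vertices. We claim:

> Either $F$ has a subgraph with more than $1+\varepsilon$ edges per vertex, or $|S^+|\ge g|S|$.

Suppose there is no such subgraph. By the defect form of Hall's theorem, we can discard at most $\varepsilon K\alpha^h|S|$ edges of $F$ and orient the rest with all out-degrees at most $1$. At least $\alpha^h|S|/16$ of the paths survive.

Each surviving path follows the orientation for some number $j$ of steps, and then goes against it. For fixed $j$, either endpoint determines the turning vertex. So the number of paths with this value of $j$ is at most
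$$\min\{K\alpha^{h-j}|S|,\ K\alpha^j|S^+|\}\le K\alpha^{h/2}\sqrt{|S||S^+|}.$$
Summing over the $h+1$ values of $j$ proves the claim.

**Conclusion.** Start from a single vertex $v$ of $\mathcal A$, and repeatedly replace $S$ by $S^+$. All these sets lie in one community, of size at most $2s<g^\ell$. So the first alternative of the claim occurs within $\ell$ steps.

Paths avoiding $Z$ are present in $\tilde G_U$. A tame vertex outside $Z$ has a radius-$h$ ball of size at most $Kd^h$ in $\tilde G_U$, because that ball avoids $Q$. Hence the dense subgraph lies in $T_\ell(v)\setminus Z$. This contradicts the maximality of the family. ∎

### 8.2 The structure of small sets

For each $u>0$ there is $\eta(u)>0$ with the following property. With probability $1-o(1)$, in a given community of size at most $2s$, every set of $m\le\eta(u)s$ vertices spans at most $(1+u)m$ edges of $G_{\rm in}$. Indeed, the expected number of violating sets is at most $\sum_m(C_u(m/s)^u)^m=o(1)$.

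Let $Z_0$ consist of:

- the communities that are larger than $2s$, or that violate this property for $u=\zeta$ or $u=\varepsilon/10$;
- the vertices on cycles of $G_{\rm in}$ of length at most $1/\zeta$;
- the vertices of degree greater than $1/\zeta$ in $G_{\rm in}$.

With probability $1-o(1)$ we have $|Z_0|=O(\zeta n)$.

For a set $S$, call $S\cap\Omega_c$ a *heavy piece* if it has more than $\eta(\zeta)s$ vertices. The other vertices of $S$ are *light*. An edge of $G[S]$ is *loose* unless it is an edge of $G_{\rm in}$ inside a heavy piece.

**Lemma 8.3.** With probability $1-o(1)$, the following holds for every $S\subseteq[n]\setminus Z_0$ with $|S|\le n^{1-c_2}$. All but $3\zeta|S|$ of its loose edges can be assigned to distinct light endpoints.

*Proof.* Put $m=|S|$ and $\eta=\eta(\zeta)$. By the defect form of Hall's theorem, it suffices to show that any set $I$ of light vertices, together with the heavy pieces, spans at most $|I|+3\zeta m$ loose edges.

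Let $G_{\rm in}[I]$ have $q$ components. A component on $w$ vertices is a tree if $w\le1/\zeta$. Otherwise it has at most $(1+\zeta)w\le w-1+2\zeta w$ edges. So $G_{\rm in}$ contributes at most $|I|-q+2\zeta m$ loose edges.

It remains to bound the contribution of $G_{\rm out}$ by $q+\zeta m$. Condition on $x$ and $G_{\rm in}$, and fix $m$ and $q$.

- The set $I$ is determined by one root per component and, for each of its vertices, the set of its $G_{\rm in}$-neighbors in $I$. This gives at most $\binom nq2^{m/\zeta}\le(n/m)^qe^m2^{m/\zeta}$ choices.
- At most $m/(\eta s)$ communities contain heavy pieces. They can be chosen in at most $(e\eta n/m)^{m/(\eta s)}=(n/m)^{o(m)}$ ways.
- These communities and $I$ have at most $m+2m/\eta$ vertices in total. They span more than $q+\zeta m$ edges of $G_{\rm out}$ with probability at most $(C_\zeta m/n)^{q+\zeta m}$.

The total failure probability is at most $\sum_{1\le m\le n^{1-c_2}}\big(C'_\zeta(m/n)^{\zeta/2}\big)^m=o(1)$. ∎

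### 8.3 Correlation with the communities

*Proof of Theorem 1.3.* Assume the events above. Apply Lemma 8.3 to each set $S_j\setminus(Z_0\cup Q)$. On these sets $G'$ agrees with $G$. Since degrees in $G'$ are at most $3\Delta$, removing $Z_0\cup Q$ costs $O(\zeta n)$ edges.

**The optimum is $O(\zeta n)$.** Delete from $G'$ the edges meeting $Z_0\cup Q$ and the unassigned loose edges. Orient each assigned edge away from its light endpoint, so that light vertices have out-degree at most $1$.

Delete each oriented edge independently with probability $\zeta$. Then delete the out-edge of every vertex at which a surviving directed trail of $m_0=\lceil\zeta^{-2}\rceil$ edges begins. In expectation, $O(\zeta n)$ edges are deleted in all.

Each remaining component lies within distance $m_0$ of a single heavy piece or a single vertex. It therefore has at most $Cs$ vertices, with $C=2(3\Delta)^{m_0+1}$. The matrix indicating which pairs share a component is feasible, and for some outcome it has value $O(\zeta n)$.

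**The heavy pieces contain expanders.** Let $e(P)$ count the edges of $G_{\rm in}$ inside $P$. By Lemmas 8.2 and 8.3, for small $\zeta$,
$$\sum_{P\text{ heavy}}(e(P)-|P|)\ge\varepsilon\sum_j|S_j|-O(\zeta n)\ge\frac\varepsilon2\sum_j|S_j|.$$
The degrees are bounded, so the pieces with $e(P)\ge(1+\varepsilon/4)|P|$ cover $\Omega(n)$ vertices. Each such piece contains a large expander, as in [Kri18]. We include a short proof.

Choose a nonempty $W\subseteq P$ maximizing $e(W)/|W|-\varepsilon|W|/(8|P|)$. The maximum is at least $1+\varepsilon/8$, so $|W|>\eta(\varepsilon/10)\,s$. For any partition of $W$ into $W_1,W_2$, comparing both parts with the maximum gives
$$e(W_1,W_2)\ge\frac{\varepsilon|W_1||W_2|}{4|P|}=\Omega\big(\min\{|W_1|,|W_2|\}\big).$$
We obtain disjoint bounded-degree expanders $W$ in $G'$. Each has $\Omega(s)$ vertices and lies inside one community of size at most $2s$. Together they cover $\Omega(n)$ vertices.

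**Rounding.** Apply Cheeger's inequality to the Gram vectors of the solution $X$:
$$\sum_W\frac1{|W|}\sum_{i,j\in W}(1-X_{ij})\le O(1)\sum_{ij\in G'}(1-X_{ij})=O(\zeta n).$$
For small $\zeta$, since $X$ is entrywise nonnegative, this gives $\sum_c\frac1{n_c}\sum_{i,j\in\Omega_c}X_{ij}=\Omega(n)$. Also $\|X\|_F^2\le Cn^2/k$. So Lemma 7.1 yields expected accuracy bounded below by a positive constant.

**Success probability.** So far, with probability at least $1/(5K)$, the algorithm succeeds on all $2\delta$-corruptions. View the sample as $n$ independent coordinates, where coordinate $i$ holds $x_i$ and the uniform variables that decide the pairs $ij$ with $j<i$.

By Fact 3.3, with probability $1-o(1)$ the sample differs from a successful one in at most $n^{2/3}$ coordinates. A $\delta$-corruption of the sample is then a $2\delta$-corruption of the successful one. The two label vectors differ in $o(n)$ places, so the accuracy changes by only $o(1)$. ∎
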